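# On the Isotopy Problem for Singular Hurwitz Curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an irreducible Hurwitz curve of degree $d$ in $\mathbb{CP}^2$ is isotopic to an algebraic curve if the Milnor numbers of its non-nodal singular points add up to at most $d/4$. Its isotopy class then depends only on the degree, the genus and the types of these points. The genus and the number of nodes are arbitrary. We also prove that an irreducible symplectic surface with nodes and at most $d/3-1$ ordinary cusps is symplectically isotopic to an algebraic curve. By examples of Moishezon, both bounds are optimal up to the constant factor.

## Introduction

Every factorization of the full twist $\Delta_d^2$ into local braids of algebraic singularities is the braid monodromy factorization of a Hurwitz curve, and hence of a singular symplectic surface in $\mathbb{CP}^2$. Kharlamov and Kulikov [11] showed that, for surfaces with nodes and ordinary cusps, the type of this factorization is a complete invariant of symplectic isotopy. The basic questions are which factorizations come from algebraic curves, and how many types exist with given singularities (see also [2]).

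The answers are known at two extremes. Smooth symplectic surfaces are isotopic to algebraic curves. This was proved up to degree 17 by Siebert and Tian [16], and in all degrees in a preprint of Gu cited in [12]. Li, Li and Sun [12] have just proved the same for all nodal surfaces. At the other extreme, Moishezon [14] found infinitely many non-isotopic irreducible curves with equal numbers of nodes and cusps, the number of cusps being less than $12d$ (see [3], [4]). Between these extremes there are results on rational curves, due to Francisco [6], Golla and Starkston [8], and Golla and Kütle [7]. We know of no earlier result that allows a growing number of non-nodal points together with arbitrary genus.

We show that the change of behaviour occurs when the number of non-nodal singularities is of order $d$. Our main result, Theorem 4.1, implies the following.

*Let $S_1,\dots,S_s$ be topological types of plane curve singularities, other than the node, and let $d\ge 4\sum\mu(S_i)$. Then the irreducible Hurwitz curves of degree $d$ and of a given genus, whose singularities are $S_1,\dots,S_s$ and nodes, are isotopic to one another and to an algebraic curve. If all the $S_i$ are ordinary cusps, it suffices that $d\ge 3s+3$.*

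For reducible curves this is false, since one can add many lines to a curve of Moishezon. Theorem 3.1 gives the statement that holds for all curves: a curve is obtained by smoothing nodes from a union of lines and of a curve whose degree is bounded by the weight of its non-nodal singularities.

The proof has three steps.

1. A filling of the link of a singularity is made holomorphic, at the price of collapsing some of its parts to singular points of no larger total weight.
2. This holomorphic curve is degenerated to an arrangement of lines, most of which carry only nodes.
3. These lines take over the singular points, one at a time, from the part of the curve that we do not control.

Several ideas come from elsewhere. The fibrewise Cauchy–Riemann equation is that of [16], and the deformation spaces are those of Shevchishin [15]. Concentrating a curve near concurrent lines is also the starting point of [12]. The second step adapts arguments of Arbarello [1] and Diaz [5], and critical values are merged in a related way in [10] and [15]. The exchange of nodes near a triple point goes back to Severi. We do not use the theorem of [12]; for $s=0$ we obtain another proof of its irreducible case.

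Section 1 contains definitions and local facts. Sections 2, 3 and 4 carry out the three steps. Section 5 draws the consequences for factorizations and symplectic surfaces.

## §1. Curves, fillings and weights

**1.1. Curves and fillings.** Let $(z,w)$ be affine coordinates in $\mathbb{CP}^2$ and let $\operatorname{pr}(z,w)=z$. The complement of the centre of this projection is the total space of $\mathcal O(1)$ over $\mathbb{CP}^1$. A *curve* of degree $m$ over a disc, or over $\mathbb{CP}^1$, is the zero set of a polynomial
$$P=w^m+a_1(z)w^{m-1}+\dots+a_m(z)$$
with smooth coefficients, subject to two conditions. The set of *critical points* $P=P_w=0$ is finite and avoids the boundary. Near each critical point the curve is complex analytic in coordinates $(z,w-c(z))$, for some smooth function $c$.

The roots $w_j(z)$ are the *sheets* of the curve. The *order* of a critical point is the vanishing order of the discriminant of the local Weierstrass factor of $P$.

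Two curves are *equivalent* if they are joined by a continuous family of curves, with continuously varying local coordinates, in which the number of critical points is constant. In such a family critical points neither merge nor split. The contact orders $\operatorname{ord}_z(w_i-w_j)$ at a critical point are semicontinuous and have a constant sum. Hence they are constant, and so is the topological type.

A critical point is *simple* if it is an ordinary vertical tangency or a node with non-vertical branches. Otherwise it is *special*. A singular point is *transversal* if the fibre is tangent to none of its branches.

Curves over $\mathbb{CP}^1$ are called *plane curves*. Those with $c=0$ are the Hurwitz curves of [11]. A local fibre-preserving isotopy makes $c=0$, also in families. Two Hurwitz curves are *isotopic* if they are joined by a family of Hurwitz curves whose singular points keep their topological types. After a small general projective transformation, all special points of a Hurwitz curve are singular and transversal. We then call the curve *generic*.

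Let $S$ be a holomorphic germ at the origin, represented over a disc over which it has no other critical point. A *filling* of $S$ is a curve of the same degree over this disc, whose sheets over the boundary are close to those of $S$. Here "close" means within a third of the distance between the sheets of $S$. Equivalence of fillings is taken through fillings, and the radius of the disc is immaterial.

We write $C\prec C'$ if $C$ is equivalent to a curve obtained from $C'$ by replacing some germs with fillings. Fillings can be carried along an equivalence, so this relation is transitive and depends only on equivalence classes.

A curve of degree two is given by $(w-c)^2=q(z)$, and its class as a filling is determined by the multiplicities of the zeros of $q$. So the only non-trivial filling of a simple point is the smoothing of a node. We call $C$ a *smoothing* of $C'$ if it is equivalent to the result of smoothing some nodes of $C'$. These nodes are called *marked*.

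**1.2. Weights.** Let $S$ be a germ of degree $m\ge2$, with branches $b$ parametrized by $u_b(t)=(t^{n_b},\beta_b(t))$. A holomorphic function $\xi$ on the normalization has a value $\xi_j$ on each sheet. Put
$$T(S)=\{\xi:\ \xi\text{ vanishes over the origin and }\ \xi_i-\xi_j=O(w_i-w_j)\ \text{ for all } i,j\}.$$
For small $\xi\in T(S)$, the sheets $w_j+\xi_j$ form a germ equivalent to $S$.

Let $e_b$ be the least integer such that $T(S)$ contains every $\xi$ that is $O(t^{e_b})$ on $b$ and zero on the other branches. Define
$$\gamma_b=e_b+n_b-1,\qquad \gamma(S)=\sum_b\gamma_b,\qquad r(S)=\sum_b(e_b+1).$$
These numbers are invariant under equivalence. For a transversal ordinary cusp, $e=2$ and $\gamma=r=3$. The *weight* $W(C)$ of a curve is the sum of $\gamma$ over its special points.

The topological type of a transversal germ determines its contact orders [17]. The germs with given contact orders form the complement of finitely many hyperplanes in $T(S)$. Hence transversal germs of the same topological type are equivalent.

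**Claim 1.1.** *Let $S$ be singular and transversal, with Milnor number $\mu$.*

(i) *$n_b\le e_b$, $\ \gamma(S)\le\mu+1$ and $r(S)\le\mu+3$.*

(ii) *The germ remains equivalent to $S$ if the $u_b$ are changed by small terms $O(t^{e_b})$, or by arbitrary terms $O(t^{e_b+2})$.*

*Proof.* All contact orders are at least $1$. So $t^{n_b-1}\notin T(S)$, which gives $n_b\le e_b$. For the same reason, every contact order of a sheet of $b$ is at most $\operatorname{ord}_b(P_w)/n_b-(m-2)$. Since $\sum_b\operatorname{ord}_bP_w=\mu+m-1$, we get
$$\sum_b e_b\le\mu+m-1-m(m-2).$$
This proves (i) for $m\ge3$. For $m=2$, either there is one branch and $e=\mu$, or there are two and $e_b=(\mu+1)/2$.

For (ii), reparametrize so that $z=t^{n_b}$ again. By transversality the change becomes a displacement $\xi$ of the sheets, of the same order in $t$. This proves the first assertion. Since $t^{e_b}$ and $t^{e_b+1}$ both lie in $T(S)$, no contact order of a sheet of $b$ exceeds $(e_b+1)/n_b$. This proves the second. ∎

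**1.3. Deformation spaces.** We use the versal deformation of a curve together with its projection.

**Lemma 1.1** ([15, §1]; see also [12, §2.2]). *For a holomorphic curve $H$ over a disc there is a holomorphic family $H_y$, with $H_0=H$, over a smooth germ $Y$ with tangent space $\mathcal O/(P,P_w)$, having the following properties. Every holomorphic curve close to $H$ is the image of some $H_y$ under a fibre-preserving biholomorphism close to the identity, and $y$ depends holomorphically on the curve. The space $Y$ is the product of the spaces $Y_p$ of the germs of $H$ at its critical points. The germ of $Y$ at a nearby point $y$ is the corresponding space for $H_y$.*

The *strata* of $Y$ are the connected components of the sets on which the number of critical points is constant. They are analytically constructible and finite in number. Curves in one stratum are equivalent.

We often consider a family over a connected complex manifold which is holomorphic near all critical points that depend on the parameter. Call a member *general* if the number of critical points is constant near it. The general members form the complement of a proper analytic subset, so *any two general members are equivalent*.

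For a special point $p$, let $I_p$ be the ideal of its local ring formed by the products $\xi P_w$ with $\xi=O(t^{e_b})$ on every branch. On the normalization, $P_w$ generates the conductor multiplied by $t^{n_b-1}$. So $I_p$ is the conductor multiplied by $t^{\gamma_b}$, and its colength is $\delta_p+\gamma_p$.

**Claim 1.2.** *If $p$ is special, the stratum of $0$ in $Y_p$ contains a smooth germ of codimension at most $\delta_p+\gamma_p-2$ whose tangent space contains the image of $I_p$. For an ordinary vertical tangency the stratum has codimension $0$. For a transversal ordinary $m$-fold point it has codimension $\delta_p+m-2$.*

*Proof.* Displacing the sheets by $\xi$ changes $P$ by $-\xi P_w$ to first order. So the elements of $I_p$ are tangent to families of equivalent germs with the same critical value. Translations add the directions $P_z$ and $P_w$. These are independent modulo $I_p$, because no non-zero combination of $1$ and $dw/dz$ lies in $T(S)$. A vertical tangency is stable. A movable point of multiplicity $m$ imposes $m(m+1)/2-2$ conditions. ∎

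We also need a form of the Omori–Yau maximum principle.

**Lemma 1.2.** *Let $\overline V$ be an irreducible analytic germ at $0\in\mathbb C^n$, and let $V\subset\overline V$ be a smooth subset whose complement is a proper analytic subset. If a smooth real function $G$ satisfies $G\le G(0)$ on $V$, then $dG|_{T_yV}\to0$ along some sequence of points $y\in V$ tending to $0$.*

*Proof.* Take a small holomorphic function $g\not\equiv0$ on $\overline V$ that vanishes on $\overline V\setminus V$. Put $u=-\log(-\log|g|^2)$. Then $u\to-\infty$ as $g\to0$, and $i\partial\bar\partial u=i\partial u\wedge\bar\partial u$.

On a small closed ball in $\overline V$, the function $G-|y|^2+\tau u$ attains its maximum at a point $y_\tau\in V$, and $y_\tau\to0$ as $\tau\to0^+$. Its Levi form at $y_\tau$ is non-positive, so $\tau|\partial u|^2$ is bounded. Hence $dG=d|y|^2-\tau\,du$ tends to zero on $T_{y_\tau}V$. ∎

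## §2. Holomorphic realization of fillings

**Theorem 2.1.** *For every filling $F$ of a germ $S$ there are holomorphic curves $H$, arbitrarily close to $S$, with $F\prec H$ and $W(H)\le W(F)$.*

The proof is by induction on the order of $S$. The case of degree one is trivial, and if $W(F)\ge\gamma(S)$ we take $H=S$. So we assume throughout this section that $m\ge2$ and
$$W:=W(F)<\gamma:=\gamma(S).$$
We represent $S$ over a neighbourhood of the closed unit disc $D$ and consider fillings over $|z|\le\frac12$. A curve is identified with its vector of coefficients $a(z)\in\mathbb C^m$, and $a^0$ is the vector of $S$. The symbol $\|\cdot\|$ denotes the $L^2$ norm on the unit circle. Constants $K$ depend only on $S$.

**2.1. A functional that detects splitting.** The monomial $t^{e_b-1}$ on the branch $b$ does not lie in $T(S)$. So a general linear functional vanishing on $T(S)$ is non-zero on each of these monomials. Write it as $\xi\mapsto\sum_b\operatorname{Res}\varphi^0\xi\,dz$, where $\varphi^0$ is a Laurent polynomial on each branch. Then $\varphi^0$ has a pole of order exactly $\gamma_b$ on $b$.

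A covector $\Lambda$ at a point $a\in\mathbb C^m$ has *components* $\varphi_j$, defined by $\Lambda\cdot da=\sum\varphi_j\,dw_j$. Their product
$$N(\Lambda,a)=\varphi_1\cdots\varphi_m$$
is a polynomial in $\Lambda$ and $a$. Let $\Lambda^0(z)$ be the covector at $a^0(z)$ with components $\varphi^0_j$. It is holomorphic for $z\ne0$, and

$$N(\Lambda^0,a^0)\ \text{ has a pole of order exactly }\gamma\text{ at }z=0.\tag{2.1}$$

Put
$$h(a)=\operatorname{Re}\oint_{|z|=1}\Lambda^0\cdot(a-a^0)\,dz .$$

**Claim 2.1.** *There is a constant $A>0$ with the following property. If $a$ is holomorphic, $\|a-a^0\|$ is small, and the curve $a$ has at the origin a critical point of the same order as $S$, then $|h(a)|\le A\|a-a^0\|^2$.*

*Proof.* The origin is the only critical point of $a$ over $|z|\le\frac12$. So the sheets of $a$ are $w_j+\xi_j$, where $\xi$ is holomorphic on the normalization of $S$. Contact orders are winding numbers over $|z|=\frac12$, so they are the same as for $S$. Hence $\xi\in T(S)$.

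Move the contour to $|z|=\frac12$. There $a-a^0=da(\xi)+O(\|a-a^0\|^2)$, and the linear term integrates to zero. ∎

We shall maximize
$$G(a)=h(a)-3A\|a-a^0\|^2 .$$

**2.2. The equation.**

**Lemma 2.1.** *For every $\varepsilon>0$, the filling $F$ is equivalent to a filling $F'$ that coincides with $S$ for $|z|\ge\varepsilon$ and whose sheets satisfy $\bar\partial w_j=f(z,w_j)$. Here $f$ is smooth, is supported in $\{|z|,|w|<\varepsilon\}$, and vanishes over a neighbourhood of the critical values of $F'$. The Lipschitz constant $\omega(z)$ of $f(z,\cdot)$ satisfies $\int\omega<\varepsilon$.*

*Proof.* Take $\varepsilon_2\ll\varepsilon_1\ll\varepsilon$. Let $\sigma(z)$ be a smooth radial map with $|d\sigma|\le K|\sigma|/|z|$, equal to $z$ for $|z|\ge\varepsilon_1$ and to $\varepsilon_1z/2|z|$ for $|z|\le\varepsilon_1/2$. Over $|z|\ge\varepsilon_2$ use the sheets of $S$ evaluated at $\sigma(z)$. By the Puiseux expansions,
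$$|\bar\partial(w_i-w_j)|\le K|w_i-w_j|/|z|,\qquad |\bar\partial w_j|\le K\varepsilon/|z| .$$
Extend the values $\bar\partial w_j$ to Lipschitz functions of $w$, smoothly and locally in $z$, and glue by a partition of unity in $z$. This gives $\omega\le K/|z|$, which contributes $O(\varepsilon_1)$ to the integral.

Next fix a representative of $F$ that lies in $|w|<\varepsilon/2$, is holomorphic over a neighbourhood of its critical values, and is radially constant near the boundary with the sheets just chosen. Choose $f$ for it, and rescale $z$ so that it fills $|z|\le\varepsilon_2$. Its contribution to $\int\omega$ is proportional to $\varepsilon_2$. ∎

New critical points may appear where $f$ is not holomorphic in $w$. To keep them analytic, we make close sheets satisfy the same equation.

**Lemma 2.2.** *There is a smooth map $\Theta:\mathbb C^m\to\mathbb C^m$, commuting with permutations, such that:*

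(i) *$\Theta-\mathrm{id}$ and $d\Theta$ are bounded, and $\Theta(w)=w$ if all the $|w_i-w_j|$ exceed a constant;*

(ii) *$\Theta_i(w)=\Theta_j(w)$ if $|w_i-w_j|\le1$;*

(iii) *near any point, $\Theta$ is a smooth function of the elementary symmetric functions of the groups of coordinates that coincide at this point.*

*Proof.* For a partition $\pi$ of the indices into $k$ blocks, let $p_\pi$ replace each coordinate by the mean of its block. Put $l_k=c^{m-k}$ with $c$ large.

Given $w$, start from singletons and merge two blocks whenever their means are less than $4l_k$ apart. The process ends with a partition whose means are at least $4l_k$ apart and whose points lie within $5l_k/c$ of their means.

Choose $\psi_\pi\ge0$ equal to $1$ on the set so described, and supported where the means are more than $3l_k$ apart and the points lie within $l_k$ of their means. It can be chosen equivariantly, as a product of cut-off functions of the differences of means and of the elementary symmetric functions of the centred blocks. Put $\Theta=\sum\psi_\pi p_\pi/\sum\psi_\pi$. ∎

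For small $\rho>0$ consider the system
$$\bar\partial w_j=f\bigl(z,\rho\,\Theta_j(w/\rho)\bigr),\qquad j=1,\dots,m.\tag{2.2}$$
Its right-hand side translates each group of close roots rigidly. So (2.2) is an equation $\bar\partial a=\Phi(z,a)$ with $\Phi$ smooth. For any solution, the local Weierstrass factors become holomorphic after subtracting the mean of their roots. Also, the discriminant satisfies
$$|\bar\partial\operatorname{Disc}|\le K\omega\,|\operatorname{Disc}| .\tag{2.3}$$
For small $\rho$ the filling $F'$ is a solution.

**2.3. The extremal problem.** Let $z_1,\dots,z_s$ be the projections of the special points of $F'$, and let $\gamma_1,\dots,\gamma_s$ be their weights. Fix a small $\eta>0$. Let $\mathcal Z$ be the set of solutions $a$ of (2.2) on the open unit disc such that:

- $a$ is of Hardy class $H^2$ near the unit circle, and $\|a-a^0\|\le\eta$;
- over $|z|\le\frac12$, the curve $a$ is a filling equivalent to $F'$, with its special points of weights $\gamma_i$ lying over the $z_i$.

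The function $\max_j|w_j|$ is subharmonic where it exceeds $2\varepsilon$. So the sheets of $a\in\mathcal Z$ are bounded by $K$ over $|z|\le\frac12$. Then $|\Phi(z,a)|\le K\omega$, and the Cauchy–Pompeiu formula gives $|a-a^0|\le K(\eta+\varepsilon)$ on $|z|=\frac12$.

A sequence $a_n\in\mathcal Z$ maximizing $G$ therefore has a subsequence converging to a solution $a^*$, locally uniformly in the disc and weakly on the circle. The limit is again a filling of $S$. Moreover,
$$h(a_n)\to h(a^*),\qquad G(a^*)\ge\sup\nolimits_{\mathcal Z}G\ge G(F')=0 .\tag{2.4}$$

**Lemma 2.3.** *If $\eta$ and $\varepsilon$ are smaller than a constant depending on $S$, and $\rho$ is small for the given $f$, then $\|a^*-a^0\|=\eta$.*

*Proof.* Suppose that $\|a^*-a^0\|<\eta$. We use three standard properties of $\bar\partial$ plus a smooth real-linear term of order zero, acting on vector functions. These are Carleman's unique continuation, and its two consequences, solvability on a disc and Runge approximation [13].

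*Step 1. An almost critical point.* Let $\mathcal K$ denote the Cauchy transform, and put $\mathcal X=H^2\oplus\mathcal KL^4(D)$. The linearization $\mathcal D=\bar\partial-d_a\Phi$ maps $\mathcal X$ onto $L^4(D)$, with complemented kernel. So the solutions near $a^*$ form a Banach manifold. By compactness of $\mathcal K$ and unique continuation, the norm of $\mathcal X$ is equivalent to $\|\cdot\|$ on $\ker\mathcal D$, uniformly near $a^*$.

Apply Lemma 1.1 to the centred factors at the critical points $p$ of $a^*$ over $|z|<\frac12$. This gives a smooth map $y$ from our manifold to $\prod Y_p$. Local solutions of $\mathcal Du=0$ can vary the centred factors in any holomorphic way. By Runge approximation, $y$ is a submersion. Choose coordinates $(y,v)$ centred at $a^*$.

The points $y(a_n)$ are defined for large $n$ and tend to $0$. In each stratum, consider the subset on which the special points lie over the prescribed $z_i$. We may assume that all $y(a_n)$ lie in one connected component of one such subset. Let $V$ be a dense open piece, as in Lemma 1.2, of an irreducible component of its closure at $0$, consisting of smooth points of the subset.

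The equivalence class of a solution uniformly close to $a^*$ is determined by the stratum of $y$. So every solution $(y,v)$ near $a^*$ with $y\in V$ lies in $\mathcal Z$, and satisfies $G\le G(a^*)$. In particular, $\partial_vG=0$ at $a^*$. Lemma 1.2 now gives a point $a=(y,0)\in\mathcal Z$ at which $dG$ has norm less than $\eta$ on the tangent space to $\{y\in V\}$.

By Lemma 1.1 and the proof of Claim 1.2, this tangent space contains every *admissible* $u\in\ker\mathcal D$. This means that, over $|z|<\frac12$, the variation of $P$ lies in $I_p$ at each special point of $a$, and the variation of $q$ vanishes at each node $(w-c)^2=q(z)$. By the Hahn–Banach theorem there is a covector function $\Lambda^\partial$ on the unit circle with
$$\|\Lambda^\partial-\Lambda^0\|\le K\eta,\qquad \operatorname{Re}\oint\Lambda^\partial\cdot u\,dz=0\quad\text{for all admissible }u .\tag{2.5}$$

*Step 2. The multiplier.* Admissibility is given by finitely many functionals, which extend continuously to $\mathcal X$. At nodes they are point values. At the $z_i$, near which $f=0$, they are combinations of Taylor coefficients, and we write them as Cauchy integrals over small circles. Since $\mathcal D$ is onto, there are a combination $l$ of these functionals and a covector function $\Lambda\in L^{4/3}(D)$ with
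$$\operatorname{Re}\oint\Lambda^\partial\cdot u\,dz=l(u)+\operatorname{Re}\int_D\Lambda\cdot\mathcal Du\;d\bar z\wedge dz\qquad(u\in\mathcal X).$$
Thus $\Lambda$ solves the adjoint equation off the support of $l$. It is holomorphic for $|z|>\varepsilon$, and of Hardy class there with boundary values $\Lambda^\partial$. We examine its components $\varphi_j$.

Across the circle around $z_i$, the jump of $\Lambda$ is a polar part at $z_i$. So $\Lambda$ continues meromorphically from the outside to $z_i$, and we use this continuation. Its residue pairing with admissible germs is zero. Hence $\varphi$ has a pole of order at most $\gamma_b$ on each branch $b$ of a special point.

At a node, use $c$ and $q$ among the local coordinates in $\mathbb C^m$. The $q$-component of $\Phi$ is zero. So $\Lambda_c$ is smooth, and $\bar\partial\Lambda_q$ is a smooth function plus a multiple of the delta function. The two components $\varphi=\frac12\Lambda_c\pm\sqrt q\,\Lambda_q$ are therefore bounded.

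No condition was imposed elsewhere. Put $\chi(z)=\prod(z-z_i)^{\gamma_i}$, a polynomial of degree $W$. We conclude that the functions $\chi\varphi_j$, and also the function $\chi N(\Lambda,a)$, are locally bounded in the open disc.

Let $E_\rho$ be the set of $z$ in the support of $\omega$ over which two sheets are within $K\rho$ of each other. Outside $E_\rho$ the equations (2.2) are not coupled. So the adjoint equation gives
$$|\bar\partial\varphi_j|\le K\omega\max_i|\varphi_i|\ \text{ everywhere},\qquad |\bar\partial\varphi_j|\le K\omega\,|\varphi_j|\ \text{ outside }E_\rho .\tag{2.6}$$
By (2.3), the discriminant is a holomorphic function times a factor bounded above and below in terms of $f$. It is bounded below on $|z|=\frac12$ and has a fixed number of zeros inside. On $E_\rho$ it is $O(\rho^2)$. Hence the area of $E_\rho$ tends to zero with $\rho$, uniformly in $a$.

*Step 3. The function $M=\max_j|\chi\varphi_j|$ is bounded on $|z|\le\frac12$ independently of $\rho$.* The elementary symmetric functions $s_k$ of the $\chi\varphi_j$ satisfy
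$$|\bar\partial s_k|\le K\omega M^k,\qquad M\le2\max_k|s_k|^{1/k}.$$
Apply the Cauchy–Pompeiu formula on a disc of a radius $\tau<\frac14$ that is small compared with $1/\sup\omega$. It shows that $M$ is bounded on this disc by $K$ times its maximum on the boundary. The same is true after multiplying all $\varphi_j$ by a holomorphic function.

Choose $\lambda$ with $e^{\lambda\tau^2}>K$, and let $z_0$ be a maximum point of $Me^{\lambda|z|^2}$ on $|z|\le\frac12$. If $|z_0|<\frac14$, multiplication by $e^{2\lambda\bar z_0(z-z_0)}$ gives $M(z_0)\le Ke^{-\lambda\tau^2}M(z_0)$, which is impossible. So
$$\max_{|z|\le1/2}M\le e^{\lambda}\max_{1/4\le|z|\le1/2}M .$$
On the annulus $\varepsilon<|z|<1$ the $s_k$ are holomorphic and belong to a Hardy class, with boundary values on the unit circle bounded by (2.5). Subharmonicity of $\log M$ gives
$$\max_{1/4\le|z|\le1/2}\log M\le\theta\max_{|z|\le1/2}\log^+M+K$$
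with a constant $\theta<1$. The two inequalities prove the bound.

*Step 4. Counting poles.* By (2.6),
$$\bar\partial(\chi N)=\alpha\,\chi N+\beta,$$
where $|\alpha|\le K\omega$ and $\beta$ is supported in $E_\rho$. By Step 3, and because $\omega=0$ near the $z_i$, the function $\beta$ is bounded independently of $\rho$. The function
$$U=e^{-\mathcal K\alpha}\chi N-\mathcal K\bigl(e^{-\mathcal K\alpha}\beta\bigr)$$
is holomorphic in the unit disc. It belongs to the Hardy class $H^{p}$ for some $p>0$ depending only on $m$.

On the unit circle, $|\mathcal K\alpha|\le K\varepsilon$ and $|\chi-z^W|\le K\varepsilon$, and the second term of $U$ tends to zero with $\rho$. By (2.5), the difference $N(\Lambda,a)-N(\Lambda^0,a^0)$ is small in $L^p$ when $\eta$ is small. Therefore the holomorphic function
$$z^{\gamma-W}U-z^\gamma N(\Lambda^0,a^0)$$
is arbitrarily small in $H^p$, and so is its value at $0$. But the first term vanishes at $0$ because $W<\gamma$, while the second has a fixed non-zero value there by (2.1). This is a contradiction. ∎

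**2.4. Proof of Theorem 2.1.** By Lemma 2.3 and (2.4), for every small $\varepsilon$ there is $a_\varepsilon\in\mathcal Z$ with $h(a_\varepsilon)\ge2A\eta^2$. Keep $\eta$ fixed and let $\varepsilon\to0$. A subsequence converges on the punctured disc. The limit is bounded near $z=0$, so it extends to a holomorphic curve $H'$ with coefficients $a'$. We have $\|a'-a^0\|\le\eta$ and $h(a')\ge2A\eta^2$. By Claim 2.1, either $H'$ avoids the origin or its germ there has smaller order than $S$.

The curves converge near the fibre $z=0$ as well. Indeed, let $w\neq0$ and $(0,w)\notin H'$. Then $P_\varepsilon(\cdot,w)$ has winding number zero on a small circle around $z=0$. All its zeros are positive, because the curve is holomorphic for $|w|>2\varepsilon$. So it has no zeros inside this circle.

Thus, for small $\varepsilon$, the curve $a_\varepsilon$ is obtained from $H'$ by inserting a filling $F_0$ at the origin and arbitrarily small holomorphic deformations at the other critical points. By induction, $F_0\prec H_0$ for an arbitrarily small holomorphic deformation $H_0$ of the germ of $H'$ at the origin, with $W(H_0)\le W(F_0)$. By Lemma 1.1, one holomorphic curve $H$ close to $H'$ realizes $H_0$ together with the other local deformations. Then $F\prec H$ and $W(H)\le W(F)$. Finally, $\eta$ was arbitrarily small. ∎

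## §3. Splitting off lines

**3.1. A dimension bound.** Let $\delta(H)$ be the sum of the $\delta$-invariants of a holomorphic curve $H$. It is upper semicontinuous in the analytic Zariski topology. By the theorem of Teissier and Raynaud, a $\delta$-constant family over a normal base has a simultaneous normalization [9, Ch. II].

**Lemma 3.1.** *Let $H_x$ be a holomorphic family of curves over an irreducible germ $(X,0)$. Suppose that $\delta(H_x)=\delta(H_0)-j$ for all $x\ne0$, where $j>0$. Then $\dim X\le j$.*

*Proof.* We may assume that $X$ is normal. Near its singular points, the normalization of $H_0$ consists of discs. Embed them disjointly in $\mathbb C\subset\mathbb{CP}^1$, with coordinate $t$. Replace them by the corresponding part of the normalization of $H_x$, identifying the boundary collars by means of $z$. Over $X\setminus0$ this gives a holomorphic family of compact connected Riemann surfaces $\Sigma_x$ of genus $j$.

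The spaces $H^1(\Sigma_x,\mathcal O)$ form a vector bundle of rank $j$. Let $v_k$ be the section that obstructs the existence of a function whose only pole is at $\infty$, with principal part $t^k$. Let $n$ be the least integer such that $v_1,\dots,v_n$ are everywhere dependent. Then $2\le n\le j+1$, and $v_n=\sum_{k<n}c_kv_k$ with meromorphic $c_k$.

Suppose that $\dim X\ge2$ and that some $c_k$ has poles arbitrarily near $0$. Replace $X$ by the normalization of a component of its polar hypersurface. This lowers $\dim X$ by one and $n$ by at least one. It therefore suffices to prove $\dim X\le n-1$ in two cases: when $\dim X=1$, which is clear, and when $\dim X\ge2$ and all the $c_k$ are holomorphic.

In the second case, let $\zeta_x:\Sigma_x\to\mathbb{CP}^1$ be the function of degree $n$ that equals $t^n-\sum c_kt^k+o(1)$ at $\infty$. By normality, $\zeta_x$ has a limit $\zeta_0$ as $x\to0$, away from the centres of the discs. By the maximum principle $\zeta_0$ is bounded near these centres, so it is a polynomial of degree $n$.

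Take small discs around the critical values of $\zeta_0$ and around its values at the centres. For small $x$, the coverings $\zeta_x$ and $\zeta_0$ are isomorphic outside these discs. Counted with multiplicity, $\zeta_x$ has $n-1+2j$ finite critical values and $\zeta_0$ has $n-1$. So one of the discs contains more critical values of $\zeta_x$ than of $\zeta_0$. Its preimage under $\zeta_x$ is then not a union of discs.

On a finite cover of $X$, the critical values in this disc are holomorphic functions $y_1,\dots,y_k$ with a common value at $0$. For $x\ne0$ they do not all coincide. Also no $n$ of them coincide, since the degree is $n$. So the equations $y_1=\dots=y_{\min(k,n)}$ define the point $0$ alone, and $\dim X\le n-1$. ∎

**Corollary 3.1.** *Let $X$ be an irreducible germ in the deformation space $Y$ of $S$, with general member $H$. Then $X$ contains an irreducible germ of codimension at most $\delta(S)-\delta(H)$ on which $\delta=\delta(S)$.*

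*Proof.* Suppose that $\delta(H)<\delta(S)$. Take a component through $0$ of the subset of $X$ where $\delta>\delta(H)$. Apply Lemma 3.1 to a transversal slice at its general point. It shows that the codimension of this component is at most the jump of $\delta$. Replace $X$ by this component and repeat. ∎

**3.2. Joins.** Let $C$ be a plane curve, and let $Q$ be an algebraic plane curve meeting the line $w=0$ transversally at general points. By a small isotopy, make $C$ holomorphic near the fibres through these points. Contract $C$ by $w\mapsto\varepsilon w$. For small $\varepsilon$ it meets $Q$ in nodes only. We call the union the *join* $C*Q$.

Its class does not change if $C$ is replaced by an equivalent curve, or if $Q$ moves in an algebraic equivalence, since the bad positions of $Q$ have complex codimension one. Also
$$(C*Q)*Q'\sim C*(Q\cup Q'),\tag{3.1}$$
where unions of algebraic curves are always taken in general position. Marked nodes are carried along all these equivalences.

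**Theorem 3.1.** *Let $C$ be a plane curve of degree $d\ge W(C)$. Then $C$ is a smoothing of the join of $d-W(C)$ lines with a curve of degree $W(C)$ that has the same special points as $C$. If $W(C)=0$, then $C$ is a smoothing of $d$ lines.*

*Proof.* Make $\infty$ a regular value, straighten the sheets near it, and apply a homothety. Then $C$ coincides for $|z|\ge\frac12$ with a union $S$ of $d$ lines $w=c_jz$. So $C$ is given by a filling $F$ of an ordinary $d$-fold point.

There are finitely many strata in the deformation space $Y$ of $S$. By Theorem 2.1 and Claim 1.2, there is an irreducible germ $X\subset Y$ at $0$ whose general member $H$ satisfies
$$F\prec H,\qquad W(H)\le W(C),\qquad \operatorname{codim}X\le\delta(H)+W(H)-2s,$$
where $s$ is the number of special points of $H$. By Corollary 3.1, $X$ contains a germ of codimension at most $\delta(S)+W(H)-2s$ in $Y$ on which $\delta=\delta(S)$.

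Let $\mathcal A$ be a general member of this germ, so that $F\prec\mathcal A$. Its normalization has Euler characteristic $d$ and $d$ boundary circles. So $\mathcal A$ is a union of $d$ graphs close to the lines of $S$. Its singular points are ordinary, of some multiplicities $m_p$. The stratum of $\mathcal A$ has codimension $\delta(S)+\sum(m_p-2)$, whence
$$\sum_p(m_p-2)\le W(H)-2s .\tag{3.2}$$

For weight zero, (3.2) says that $\mathcal A$ is nodal. In general, at most $s$ points of $\mathcal A$ have fillings of positive weight. By (3.2), their multiplicities add up to at most $W(H)$. Apply the case of weight zero to the other multiple points. By Lemma 1.1, we may then assume that all of them are nodes. Thus $d-W(C)$ of the graphs carry only nodes.

Deform these graphs to lines. Then make the slopes of the lines large, keeping them away from the slopes of the remaining graphs $\mathcal A'$. Both steps take place in connected holomorphic families, and the initial and final curves are general members. So $\mathcal A$ is equivalent to the join of $\mathcal A'$ with $d-W(C)$ lines. Inserting the fillings at the singular points of $\mathcal A'$ gives the required curve. ∎

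## §4. Classification of irreducible curves

**4.1. Algebraic blocks.** Let $S$ be a transversal singular germ other than a node. Consider the collections of maps $R_b:\mathbb{CP}^1\to\mathbb{CP}^2$, one for each branch, such that
$$\deg R_b=e_b+1,\qquad R_b(x)=u_b(x)+O(x^{e_b}).$$
The conditions are linear in the homogeneous coordinates of $R_b$. So these collections form a connected manifold. Let $Q(S)$ be the union of the images of a general collection.

**Claim 4.1.** *$Q(S)$ is a plane curve of degree $r(S)$. It has one special point, and this point is equivalent to $S$.*

*Proof.* Two further Taylor coefficients of $R_b$ can be prescribed. By Claim 1.1(ii), the germ at the origin is equivalent to $S$ on an open set of collections, and hence for a general one.

A general $R_b$ does not map into a line. By the Euler sequence, both summands of $R_b^*T\mathbb{CP}^2$ then have degree at least $e_b+2$. After imposing vanishing to order $e_b$ at $0$, their degrees are at least $2$. So $R_b$ varies freely on every subscheme of length three in $\mathbb{CP}^1\setminus0$. By transversality, a general collection avoids the centre of projection, does not return to the origin, and has only simple critical points elsewhere. ∎

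**4.2. Transport of a singular point.** Let $B$ be a plane curve with a singular point $p$ whose germ is $S$. Let $B^\natural$ be obtained by a general small perturbation of the parametrizations $u_b$, which replaces $p$ with simple points.

**Lemma 4.1.** *Take the join of $B$ with $r(S)$ lines, and assign $e_b+1$ of them to each branch $b$. On each line smooth one node, lying on its assigned branch near $p$. The result is a smoothing of $B^\natural*Q(S)$.*

*Proof.* We may assume that $p$ is the origin, that $B$ is holomorphic over $|z|\le1$, and that $p$ is its only critical point there.

For each branch choose general points $x_{b,1},\dots,x_{b,e_b+1}\in\mathbb C^*$ and a general $\mathbb C^2$-valued polynomial $q_b$ of degree one, such that the vectors $q_b(x_{b,k})$ have distinct and very large slopes. Over $|z|\ge\frac12$, the lines through the origin with these slopes stay outside a neighbourhood of the zero section that contains $B$. Consider the maps
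$$U_b(t)=u_b(t)+g_b(t)+R_b(t/\lambda),\qquad R_b(x)=\frac{E_b(x)+\sigma x^{e_b}q_b(x)}{\prod_k(x-x_{b,k})}.$$
Here $\lambda,\kappa,\sigma$ are non-zero parameters, and $g_b$ is a polynomial of a fixed large degree with $g_b(0)=0$. The polynomial $E_b$, of degree less than $e_b$, is determined by
$$U_b(\lambda x)=u_b(\kappa x)+O(x^{e_b}).$$
We have $E_b=0$ if $g_b=0$ and $\kappa=\lambda$. In general, $E_b=O(|\lambda|+|\kappa|)$. We also let $q_b$ and $x_{b,k}$ vary slightly.

Let $\Omega$ be the open set of parameters on which $\lambda$, $\sigma$, $g_b$ and $E_b/\sigma$ are small. Near a pole, $U_b$ equals a vector close in direction to $q_b(x_{b,k})$, divided by $t/\lambda-x_{b,k}$, plus a small term. So near $|z|=\frac12$ the image of $U_b$ is close to the union of $b$ and its lines. Glue these images by a cut-off to the rest of $B$ and of the lines. This gives a family of plane curves over $\Omega$. It is holomorphic over $|z|<\frac12$, and its critical points elsewhere are fixed. We describe two of its members.

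First take $g_b=0$ and $\kappa=\lambda$, and let $\sigma\to0$. The limit is the union of $B$ and of general steep lines through the points $u_b(\lambda x_{b,k})$. For small $\sigma$ exactly these nodes are smoothed. The germ at the origin stays equivalent to $S$ by Claim 1.1(ii). Increasing the slopes of the lines shows that this member is equivalent to the curve in the statement.

Next fix $\sigma$, fix $|\kappa|\ll|\sigma|$, fix general values of $q_b$, $x_{b,k}$ and $g_b$, and let $\lambda\to0$. In the coordinate $t$, the limit maps are $u_b+g_b+R_b(\infty)$, and they give $B^\natural$. In the coordinate $x=t/\lambda$, the limit maps have degree $e_b+1$ and jets $u_b(\kappa x)$. Up to rescaling $x$, they fill an open subset of the family of 4.1, so they give $Q(S)$. The two curves meet in nodes only. For small $\lambda$ our member is obtained by smoothing the nodes $R_b(\infty)$. Translating $Q(S)$ slightly and stretching it in the direction of $w$ shows that $B^\natural\cup Q(S)\sim B^\natural*Q(S)$.

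Both members are general in $\Omega$. Indeed, under a small change of parameters the simple points of a parametrized curve persist, and so does the germ at the origin. They also lie in one component of $\Omega$: first increase $\sigma$, then decrease $\lambda=\kappa$, and then change $\kappa$ and $g_b$. Hence they are equivalent. ∎

**4.3. The main theorem.** For a topological type, the numbers $\gamma$ and $r$ are those of a transversal germ.

**Theorem 4.1.** *Let $S_1,\dots,S_s$ be topological types of singularities other than the node, and suppose that*
$$d\ge r(S_1)+\dots+r(S_i)+\gamma(S_i)+\dots+\gamma(S_s)\qquad(i=1,\dots,s).\tag{4.1}$$
*Let $0\le g\le\frac12(d-1)(d-2)-\sum\delta(S_i)$. Then the irreducible Hurwitz curves of degree $d$ and geometric genus $g$, whose singularities are $S_1,\dots,S_s$ and nodes, form exactly one isotopy class. This class contains algebraic curves, and all generic curves in it are equivalent.*

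*Condition (4.1) holds if $d\ge4\sum\mu(S_i)$. For $s$ ordinary cusps it holds if $d\ge3s+3$.*

*Proof.* By Claim 1.1, the right-hand side of (4.1) is at most $\sum_k(\mu(S_k)+3)+\mu(S_i)+1$. This is at most $4\sum_k\mu(S_k)$, since all $\mu(S_k)\ge2$. For cusps it equals $3s+3$.

Let $C$ be a generic curve as in the statement. Put $Q_i=Q(S_i)$, and let $C^{st}$ be the union of $Q_1,\dots,Q_s$ and $d-\sum r(S_i)$ lines in general position.

*Step 1. $C$ is a smoothing of $C^{st}$.* We show by induction that $C$ is a smoothing of $B_i*(Q_1\cup\dots\cup Q_i)$, where the special points of $B_i$ are $S_{i+1},\dots,S_s$. Start with $B_0=C$.

By Theorem 3.1 and (4.1), $B_i$ is a smoothing of the join of a curve $B$ with at least $r(S_{i+1})$ lines. Select $r(S_{i+1})$ of these lines. Move them so that they cross $w=0$ over a small disc of regular values next to the fibre of $S_{i+1}$.

Let $L$ be a selected line. By (3.1), $C$ is obtained from a join $C'*L$ by smoothing only nodes on $L$. Here $C'$ is the rest of the curve, with its marked nodes already smoothed. Since $C$ is irreducible, every component of $C'$ has a marked node on $L$. When the crossing point of $L$ with $w=0$ follows a loop, the nodes on $L$ are permuted by the monodromy of $C'$. This monodromy is transitive on the sheets of each component. So we can put a marked node of $L$ on any prescribed sheet, without changing the marking on the rest of the curve.

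Do this for the selected lines in turn. The marked nodes then include those required in Lemma 4.1. That lemma and (3.1) complete the induction step, with $B_{i+1}$ the join of $B^\natural$ and the unselected lines. Finally, $B_s$ has weight zero, so it is a smoothing of lines.

*Step 2. Every smoothing of $C^{st}$ is equivalent to an algebraic curve.* Let $\mathcal I\subset\mathcal O_{C^{st}}$ be the ideal equal to $I_p$ at the special points and to the conductor at the nodes. By adjunction, $\mathcal I(d)$ is the direct image of a line bundle on the normalization. This bundle has degree $1$ on each line. On the rational component through a branch $b$ it has degree
$$-2+3(e_b+1)-\gamma_b>0,$$
because $\gamma_b<2e_b$. So $H^1(\mathcal I(d))=0$.

The linear system of curves of degree $d$ is therefore transversal to the product of the smooth germs given by Claim 1.2. Hence any set of nodes can be smoothed algebraically, while the other nodes and the special points persist.

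*Step 3. Uniqueness.* Call a marking of $C^{st}$ *connected* if its smoothing is irreducible. We show that connected markings of the same size give equivalent curves. If $s>0$, then $C^{st}$ contains at least $\gamma(S_s)\ge2$ lines besides the blocks. Leaving aside the trivial case $d\le2$, we may thus fix a line $L\subset C^{st}$ and assume that there are at least two other components.

Let $e$ be a node not on $L$, with branches on components $A$ and $A'$, possibly equal. Let $l\in L\cap A$ and $l'\in L\cap A'$ be distinct nodes. We use the following rule.

*If $l'$ is marked, then the states of $e$ and $l$ may be exchanged.*

Only the case where exactly two of the three nodes are marked needs proof. Lines with two chosen points, one on $A$ and one on $A'$, form an irreducible family. So $L$ can be moved through general lines until $l$, $l'$ and $e$ form a small triangle. Deformations of an ordinary triple point with a chosen singular point form a connected manifold. Smoothing any two vertices of the triangle gives a general member of it, so these smoothings are equivalent. Now move $L$ back along the same path. This proves the rule.

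Suppose that $A$ has no marked node on $L$, but is joined by a marked node $e$ to a component that has one. The rule moves the mark from $e$ to $L\cap A$. By connectedness, we reach a marking in which every component $A\ne L$ has a marked node $l_A$ on $L$.

Take $A'\ne A$ and $e\in A\cap A'$. The rule allows the transposition of $e$ with any node of $L\cap A$, and hence any permutation of $L\cap A$. So we may assume that the nodes $l_A$ are prescribed in advance.

The following transpositions of the remaining nodes are now available.

- A node $e$ with a branch on $A$, not on $L$, may be exchanged with any node of $L\cap A$ other than $l_A$.
- Nodes $e\in A\cap A'$ and $e'\in A'\cap A''$ may be exchanged whenever $A\ne A'\ne A''$ and none of these components is $L$. To do so, exchange $l_{A'}$ successively with $e$, $e'$ and $e$.

These transpositions connect all the remaining nodes, so they generate the full symmetric group on them. Therefore the class of the smoothing depends only on the number of marked nodes, that is, on the genus. Connected markings range from a spanning tree to the set of all nodes, so every genus in the stated range occurs. ∎

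## §5. Factorizations and symplectic surfaces

A singular symplectic surface in $\mathbb{CP}^2$, in the sense of [11, §4], has a braid monodromy factorization type with respect to a generic pencil. This type is realized by a generic Hurwitz curve [11, Theorem 3.1]. The factorization determines the singularity types, the irreducible components and their genera. Equivalent generic curves have the same factorization type, once their critical values are made distinct. So Theorem 4.1 gives the following.

**Theorem 5.1.** *Let $C$ be an irreducible singular symplectic surface of degree $d$ whose non-nodal singular points have total Milnor number at most $d/4$. Then its braid monodromy factorization type is that of an algebraic curve. This type depends only on $d$, the genus and the topological types of the singular points.*

For surfaces with nodes and ordinary cusps, equality of generic factorization types is equivalent to $C^1$-smooth symplectic isotopy [11, Proposition 4.2].

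**Theorem 5.2.** *An irreducible symplectic surface of degree $d$ in $\mathbb{CP}^2$, with $\nu$ positive nodes, $\kappa\le d/3-1$ ordinary cusps and no other singularities, is symplectically isotopic to an algebraic curve. Two such surfaces are symplectically isotopic if and only if they have the same $d$, $\nu$ and $\kappa$.*

In the same range this decides when two cuspidal factorizations have the same type. Let $a_1$ denote a standard generator of the braid group $B_d$.

**Corollary 5.1.** *Consider the factorizations of $\Delta_d^2$ into conjugates of $a_1$, $a_1^2$ and $a_1^3$ that have at most $d/3-1$ factors of the third kind and whose factors generate a transitive group of permutations. Two of them are related by Hurwitz moves and simultaneous conjugation if and only if they have equal numbers of factors of each kind.*

**Remark 5.1.** Moishezon's curves have degree $d=9p(p-1)$ and $27(p-1)(4p-5)<12d$ cusps. For infinitely many $p$ they form infinitely many isotopy classes, and all but finitely many of these contain no algebraic curve [14], [3], [4]. So the constant $1/3$ in Theorem 5.2 cannot be replaced by $12$, and the constant $1/4$ in Theorem 5.1 cannot be replaced by $24$. We have not determined the best constants.

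**Problem.** Is every irreducible symplectic surface with nodes and fewer than $3d$ ordinary cusps isotopic to an algebraic curve?
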